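\documentclass[11pt]{amsart}

\usepackage[a4paper,hmargin=3.2cm,vmargin=3.5cm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\CP{\mathbb{CP}}
\newcommand\Ascr{\mathscr{A}}
\newcommand\Escr{\mathscr{E}}
\newcommand\Gscr{\mathscr{G}}
\newcommand\Oscr{\mathscr{O}}
\newcommand\Zscr{\mathscr{Z}}
\newcommand\bH{\mathbf{H}}
\newcommand\bQ{\mathbf{Q}}
\newcommand\Gr{\mathrm{Gr}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{center}
{\bf\LARGE A linear Picard theorem for Gauss maps\\[1mm]
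of complete minimal surfaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{quote}
{\small
\noindent{\bf Abstract}\hspace*{0.1cm}
By theorems of Fujimoto and Ru, the generalised Gauss map of a complete nonflat minimal surface in $\R^n$ omits at most $n(n+1)/2$ hyperplanes in general position, and this number is attained. We prove that for generic hyperplanes the true order of growth is linear: the Gauss map omits fewer than $73n$ of them, and it can omit $2n-4$. Moreover, with fewer than $673n$ exceptions, it meets each of the hyperplanes transversely, and does so infinitely often if the total curvature is infinite. We also prove the corresponding curvature estimate. The main ingredient is a positivity theorem, uniform in $n$, for the space of lines in $\CP^{n-1}$, whose proof uses a free group of M\"obius transformations.

\smallskip
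\noindent{\bf Keywords}\hspace*{0.1cm}
Complete minimal surface, Gauss map, Picard theorem, ramification, curvature estimate, hyperplane arrangement, ample line bundle

\smallskip
\noindent{\bf Mathematics Subject Classification (2020)}\hspace*{0.1cm}
Primary 53A10. Secondary 14C20, 32H25, 32H30, 53C42

\smallskip
\noindent{\bf Date}\hspace*{0.1cm}
}
\end{quote}

\section{Introduction and main results}
\label{sec:intro}

\noindent
The Gauss map of a minimal surface in $\R^n$ is a holomorphic curve in a quadric in $\CP^{n-1}$. Every holomorphic map from an open Riemann surface to this quadric occurs \cite{AFL}, but it need not come from a {\em complete} surface. Alarc\'on and L\'arusson showed that the difference is invisible to homotopy theory \cite{AL}. It is detected by value distribution theory, in a line of work that for general $n$ goes back to Chern and Osserman \cite{CO}. In 1988, Fujimoto proved that the normals of a complete nonflat minimal surface in $\R^3$ omit at most four directions \cite{Fujimoto88}. The counterpart of his theorem in $\R^n$ says that the Gauss map omits at most
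\[
	n(n+1)/2
\]
hyperplanes in general position. It is due to Fujimoto for linearly nondegenerate Gauss maps \cite{Fujimoto90} and to Ru in general \cite{Ru91}. Fujimoto showed that the number is attained when $n$ is odd or at most $16$, and Katsuta has recently shown that it is attained for every $n\ge3$ \cite{Katsuta}.

The extremal examples omit very special arrangements of hyperplanes, built from the osculating spaces of a rational normal curve. In this paper, we show that the quadratic growth is confined to special arrangements. For generic hyperplanes, the number that can be omitted grows linearly with $n$. A linear bound even holds for the number of hyperplanes that the Gauss map is allowed to touch but not to cross transversely.

Let us fix our notation. Riemann surfaces are connected and $n\ge3$. If $u:M\to\R^n$ is a conformal minimal immersion of an open Riemann surface and $z$ is a local holomorphic coordinate, then $f=2\,\partial u/\partial z$ is a holomorphic map into $\C^n\setminus\{0\}$. The {\em Gauss map} of $u$ is
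\[
	\Gscr(u)=[f]:M\to \bQ^{n-2}=\{[z_1:\cdots:z_n]\in\CP^{n-1}: z_1^2+\cdots+z_n^2=0\}.
\]
The induced metric and its Gauss curvature $K\le0$ are given by
\begin{equation}\label{eq:metric}
	ds^2=\tfrac12|f|^2|dz|^2,\qquad |K|\,dA=\Delta\log|f|,
\end{equation}
where we regard the Laplacian of a function as a measure, so that it does not depend on the coordinate. The immersion is {\em flat} if $K\equiv0$ or, equivalently, if $\Gscr(u)$ is constant. See \cite{Osserman} for this background.

Let $H\subset\CP^{n-1}$ be the hyperplane defined by a linear form $\lambda$. The Gauss map {\em omits} $H$ if $\lambda(f)$ has no zeros, and it {\em meets $H$ transversely} at the simple zeros of $\lambda(f)$. Hyperplanes are in {\em general position} if any $n$ or fewer of their defining forms are linearly independent. We denote by $\Ascr_q\cong(\CP^{n-1})^q$ the variety of all $q$-tuples $\bH=(H_1,\ldots,H_q)$ of hyperplanes. A statement holds for {\em generic} $\bH$ if it holds on a nonempty Zariski open subset of $\Ascr_q$.

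Here is our first main result. We stress that the set of admissible $\bH$ does not depend on the surface, and that no nondegeneracy is required of the Gauss map beyond being nonconstant.

\begin{theorem}\label{th:picard}
Let $n\ge3$ and $q\ge1$. For generic $(H_1,\ldots,H_q)\in\Ascr_q$, every complete nonflat conformal minimal immersion $u:M\to\R^n$ of an open Riemann surface has the following properties.

{\rm(a)} $\Gscr(u)$ omits fewer than $73n$ of the hyperplanes.

{\rm(b)} With fewer than $673n$ exceptions, $\Gscr(u)$ meets each of the hyperplanes transversely at some point of $M$.

{\rm(c)} If $u$ has infinite total curvature, then fewer than $73n$ of the hyperplanes are met at only finitely many points of $M$, and fewer than $673n$ of them are met transversely at only finitely many points of $M$.
\end{theorem}

Part (a) improves on the Fujimoto--Ru bound for $n\ge145$. Part (b) should be compared with Ru's ramification theorem \cite{Ru93}. For a complete surface whose Gauss map is linearly nondegenerate and meets $H_j$ only with multiplicity at least $r_j$, that theorem gives
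\[
	\sum_{j=1}^q\Big(1-\frac{n-1}{r_j}\Big)\le\frac{n(n+1)}2 .
\]
This carries no information about multiplicities below $n$, whereas (b) applies to multiplicity two in every dimension. Part (c) is a linear counterpart of theorems of Mo and Osserman \cite{MO} and Mo \cite{Mo}.

Our second main result is a local version of the first. Osserman and Ru proved such an estimate for Gauss maps that omit more than $n(n+1)/2$ hyperplanes in general position \cite{OR}. We write $d(p)\in(0,\infty]$ for the infimum of the lengths of the divergent paths in $M$ that start at $p$.

\begin{theorem}\label{th:estimate}
Let $n\ge3$ and $q\ge1$. For generic $(H_1,\ldots,H_q)\in\Ascr_q$, there is a constant $c$ with the following property. If the Gauss map of a conformal minimal immersion $M\to\R^n$ omits $73n$ of the hyperplanes, or if there are $673n$ of them that it nowhere meets transversely, then
\[
	|K(p)|\le\frac{c}{d(p)^2}\quad\text{for all }p\in M.
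\]
\end{theorem}

A unit vector $\xi\in\R^n$ defines the hyperplane $\sum\xi_iz_i=0$. The Gauss map meets it at the critical points of the height function $\langle u,\xi\rangle$, and does so transversely at the nondegenerate ones. A proper subvariety of $\Ascr_q$ meets the real points of $\Ascr_q$ in a closed set of measure zero, so Theorem \ref{th:picard} has the following consequence.

\begin{corollary}\label{co:height}
For almost every choice of $673n$ directions in $\R^n$, the following holds. On every complete nonflat minimal surface in $\R^n$, one of the corresponding height functions has a nondegenerate saddle point. If the total curvature is infinite, then one of them has infinitely many.
\end{corollary}

Theorems \ref{th:picard} and \ref{th:estimate} are deduced in Section \ref{sec:proofs} from an algebraic statement, Theorem \ref{th:technical}. Roughly speaking, it says that on any ruled surface of degree $e$ in $\CP^{n-1}$, the curves traced by $q$ generic hyperplanes, with the rulings they contain discarded, have average degree at least $\tau e$. Here $\tau$ is as close to $1$ as we please once the {\em ratio} $q/n$ is large. We apply this to the tangent lines of the Gauss map, and need $\tau>2/3$ for omitted hyperplanes and $\tau>5/6$ for tangent ones. To prove the algebraic statement, we specialise the hyperplanes to a bounded number of rational curves in the dual space. These curves are constructed from a free group of M\"obius transformations. The independence of the dimension comes from the fact that a finite forest has no more edges than vertices.

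The closest earlier work that we know of is the following. Huynh showed that the Gauss map of a complete nonflat minimal surface cannot omit a generic hypersurface of degree above $n^{n+2}(n+1)^{n+2}$ \cite{Huynh}; see also \cite{CH}. Darondeau and Rousseau \cite{DR}, extending an example of Noguchi, and then D\'erand \cite{Derand} studied the logarithmic and orbifold cotangent bundles of hyperplane arrangements. In particular, D\'erand proved that the logarithmic cotangent bundle of $4n-6$ generic hyperplanes in $\CP^{n-1}$ is ample modulo the boundary. For minimal surfaces, which may be conformally hyperbolic, ampleness alone does not suffice: one needs a definite amount of positivity, and this is what Theorem \ref{th:technical} supplies. For algebraic curves, and hence for surfaces of finite total curvature, linear bounds for very general divisors belong to the theory of algebraic hyperbolicity \cite{Chen}.

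Several of our tools are borrowed. Specialising points onto curves goes back at least to Nagata \cite{Nagata}, and the passage from one special configuration to the generic one by openness of positivity is used in hyperbolicity by Brotbek \cite{Brotbek}, among others. Our special arrangement was suggested by the subspace designs of Guruswami and Kopparty \cite{GK} and by the use of group actions to construct dimension expanders \cite{LZ}. The reduction to bounded curvature follows \cite{OR}, and the comparison with a flat metric is a device of Osserman \cite{Osserman} and Fujimoto \cite{Fujimoto88}.

\begin{remark}
Genericity cannot be weakened to general position. For Theorem \ref{th:picard}(a), this is shown by the examples of Fujimoto and Katsuta with $n\ge145$. For (b), take $n=3$ and any number of distinct tangent lines to the conic $\bQ^1$. They are in general position, and no Gauss map meets any of them transversely.
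\end{remark}

In Section \ref{sec:lower} we check that the linear order of growth in Theorem \ref{th:picard}(a) and (b) and in Theorem \ref{th:estimate} is optimal.

\begin{theorem}\label{th:lower}
Let $n\ge3$. For generic $(H_1,\ldots,H_{2n-4})\in\Ascr_{2n-4}$, there is a complete nonflat conformal minimal immersion of the disc into $\R^n$ whose Gauss map omits $H_1,\ldots,H_{2n-4}$.
\end{theorem}

We do not expect the constants $73$ and $673$ to be sharp. The exact number of generic hyperplanes that can be omitted remains to be determined, and so does the set of exceptional arrangements.

\section{The main technical theorem}
\label{sec:technical}

\noindent
Let $\Gr$ be the Grassmannian of lines in $\CP^{n-1}$. To $\bH=(H_1,\ldots,H_q)\in\Ascr_q$ we attach the projective algebraic set
\[
	X_\bH=\{(\ell,p_1,\ldots,p_q)\in\Gr\times(\CP^{n-1})^q : p_j\in\ell\cap H_j\text{ for all }j\}.
\]
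On $\Gr\times(\CP^{n-1})^q$, let $A$ be the pullback of the Pl\"ucker line bundle of $\Gr$, and let $B_j$ be the pullback of $\Oscr(1)$ from the $j$-th copy of $\CP^{n-1}$. For $\tau\in\Q$, we consider the $\Q$-line bundle
\[
	D_\tau=\frac1q\sum_{j=1}^qB_j-\tau A.
\]

\begin{theorem}\label{th:technical}
Let $n\ge3$, $k\ge2$, and $m\ge n$ be integers, and set
\[
	q=2k^2m,\qquad \tau_0=\Big(1-\frac1{2k}\Big)\Big(1-\frac{n-1}m\Big).
\]
If $\tau\in[0,\tau_0)$ is rational, then $D_\tau$ is ample on $X_\bH$ for generic $\bH\in\Ascr_q$.
\end{theorem}

Recall that a $\Q$-line bundle is {\em nef\,} if it has nonnegative degree on every curve. The theorem reduces to the following statement about a single arrangement, which will not be in general position.

\begin{lemma}[The special arrangement]\label{lem:special}
With the notation of Theorem \ref{th:technical}, there is $\bH^0\in\Ascr_q$ such that $D_{\tau_0}$ is nef on $X_{\bH^0}$.
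\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:technical} assuming Lemma \ref{lem:special}]
The class $D_{-1}$ is ample on the product $\Gr\times(\CP^{n-1})^q$, and $D_\tau$ is a linear combination of $D_{-1}$ and $D_{\tau_0}$ with positive coefficients. The sum of an ample class and a nef class is ample \cite[Corollary 1.4.10]{Lazarsfeld}, so $D_\tau$ is ample on $X_{\bH^0}$. The sets $X_\bH$ are the fibres over $\Ascr_q$ of a closed algebraic subset of $\Ascr_q\times\Gr\times(\CP^{n-1})^q$. For a line bundle on the source of a proper morphism, flat or not, ampleness on the fibre is a Zariski open condition on the base \cite[Theorem 1.2.17]{Lazarsfeld}. Since ampleness depends only on the reduced structure of the fibre, the theorem follows.
\end{proof}

We now construct $\bH^0$. Identify $\C^n$ with the space $V$ of homogeneous polynomials of degree $n-1$ on $\C^2$. Choose $\gamma_1,\ldots,\gamma_k\in\mathrm{SL}_2(\C)$ whose images in $\mathrm{PSL}_2(\C)$ freely generate a free group $F$. This is possible because $z\mapsto z+2$ and $z\mapsto z/(2z+1)$ generate a free group of rank two, which has free subgroups of every finite rank. Choose $a_1,\ldots,a_m\in\C^2\setminus\{0\}$ representing distinct points of $\CP^1$, none of them fixed by any $\gamma_i$. The linear forms
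\begin{equation}\label{eq:forms}
	\lambda_{i,c,l}(P)=P(a_l)+c\,P(\gamma_ia_l),\qquad P\in V,
\end{equation}
where $i\in\{1,\ldots,k\}$, $c\in\{1,\ldots,2k\}$, and $l\in\{1,\ldots,m\}$, are nonzero. We let $\bH^0$ consist of the $q=2k^2m$ hyperplanes that they define.

For the rest of the section, fix a compact Riemann surface $C$ and a holomorphic map $C\to X_{\bH^0}$. Its first component is given by a subbundle $S$ of rank two of $C\times V$. The dual bundle $E=S^*$ is globally generated, and we set
\[
	e=\deg E=A\cdot C.
\]
For a nonzero section $\sigma$ of $E$, let $z(\sigma)$ be the number of its zeros, counted with multiplicity. This is the degree of the line subbundle generated by $\sigma$. The quotient of $E$ by that subbundle is globally generated, so $z(\sigma)\le e$. For the zero section, we define $z(0)=e$.

Let $\lambda_j$ be the form that defines the $j$-th hyperplane. We claim that
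\begin{equation}\label{eq:B}
	B_j\cdot C\ge e-z(\lambda_j|_S).
\end{equation}
Indeed, the component $p_j$ of our map is given by a line subbundle $L_j\subset S$ on which $\lambda_j$ vanishes, and $B_j\cdot C=-\deg L_j\ge0$. This proves \eqref{eq:B} if $\lambda_j|_S=0$. Otherwise, $\lambda_j|_S$ is a nonzero section of the line subbundle $(S/L_j)^*$ of $E$, whose degree is $e-B_j\cdot C$, and \eqref{eq:B} is an equality.

To count the zeros of the forms \eqref{eq:forms}, we let the point $a_l$ vary. On the surface $Y=C\times\CP^1$, consider the rank two bundle $\Escr=E\boxtimes\Oscr(n-1)$. For $x\in C$ and $a\in\C^2$, let $s(x,a)\in E_x$ be the functional $P\mapsto P(a)$ on $S_x$. It is homogeneous of degree $n-1$ in $a$, so $s$ is a section of $\Escr$. So are
\[
	s_i(x,a)=s(x,\gamma_ia)\qquad\text{and}\qquad s_{i,c}=s+c\,s_i.
\]
By construction,
\begin{equation}\label{eq:restriction}
	s_{i,c}(\cdot,a_l)=\lambda_{i,c,l}|_S.
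\end{equation}
We have $s\wedge s_i\not\equiv0$. Otherwise, for a basis $P_1,P_2$ of a fibre of $S$, the nonconstant rational function $P_1/P_2$ on $\CP^1$ would be invariant under $\gamma_i$, which has infinite order. In particular, none of the sections $s$, $s_i$, $s_{i,c}$ is zero.

For an irreducible curve $Z\subset Y$, let $\zeta(Z)\ge0$ be its intersection number with a fibre $C\times\{\mathrm{pt}\}$. For a nonzero section $t$ of a vector bundle on $Y$, let $\ord_Zt$ be the least order of vanishing along $Z$ of the components of $t$ in a local frame, and set
\[
	\zeta(t)=\sum_Z\zeta(Z)\ord_Zt.
\]
The first of the following two claims separates the zeros that move with $a$, which are counted by $\zeta$, from the remaining ones. This is the only place where the dimension affects the estimates. The second claim bounds the moving zeros.

\begin{claim}\label{cl:isolated}
For every nonzero section $t$ of $\Escr$,
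\[
	\sum_{l=1}^m\big(e-z(t(\cdot,a_l))\big)\ge(m-n+1)\big(e-\zeta(t)\big).
\]
\end{claim}

\begin{proof}
Write $\zeta=\zeta(t)$ and $\Gamma=\sum_Z(\ord_Zt)Z$. Then $\Oscr_Y(\Gamma)\cong L\boxtimes\Oscr(\delta)$, where $L$ is a line bundle of degree $\zeta$ on $C$ and $\delta=\Gamma\cdot(\{\mathrm{pt}\}\times\CP^1)\ge0$. Dividing $t$ by an equation of $\Gamma$ gives a section $\tilde t$ of
\[
	(E\otimes L^{-1})\boxtimes\Oscr(n-1-\delta)
\]
with finitely many zeros. Hence $\delta\le n-1$. The length of the zero scheme of $\tilde t$ is the second Chern number of this bundle, namely $(e-2\zeta)(n-1-\delta)$.

Let $C_l=C\times\{[a_l]\}$. If $C_l$ is not a component of $\Gamma$, then $z(t(\cdot,a_l))=\zeta+\epsilon_l$, where $\epsilon_l$ is the number of zeros of $\tilde t|_{C_l}$. The zero schemes of the restrictions $\tilde t|_{C_l}$ are disjoint closed subschemes of the zero scheme of $\tilde t$, so
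\[
	\sum\epsilon_l\le(e-2\zeta)(n-1-\delta)\le(e-\zeta)(n-1-\delta).
\]
If $C_l$ is a component of $\Gamma$, which happens for at most $\delta$ values of $l$, then $z(t(\cdot,a_l))=e=\zeta+(e-\zeta)$. Restricting $t$ to a general fibre $C\times\{\mathrm{pt}\}$ shows that $e-\zeta\ge0$. Altogether,
\[
	\sum_{l=1}^mz(t(\cdot,a_l))\le m\zeta+(e-\zeta)(n-1-\delta)+\delta(e-\zeta)=m\zeta+(n-1)(e-\zeta),
\]
which is the asserted inequality.
\end{proof}

\begin{claim}\label{cl:moving}
We have $\ \sum_{i=1}^k\sum_{c=1}^{2k}\zeta(s_{i,c})\le ke$.
\end{claim}

\begin{proof}
The group $F$ acts on $Y$ through the second factor. It preserves $\zeta$, and $\ord_Zs_i=\ord_{\gamma_iZ}s$. In particular, $\zeta(s_i)=\zeta(s)$. Set
\[
	\mu_i(Z)=\min\{\ord_Zs,\,\ord_{\gamma_iZ}s\}.
\]

Fix $i$ and $Z$. Any two of the $2k+2$ sections $s,s_i,s_{i,1},\ldots,s_{i,2k}$ form a basis of the complex vector space spanned by $s$ and $s_i$. Therefore all of them have order at least $\mu_i(Z)$ along $Z$, and at most one has larger order. Choose two of them, including the one of larger order if there is one. Their wedge product is a nonzero constant multiple of $s\wedge s_i$, so
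\[
	\ord_Zs+\ord_Zs_i+\sum_{c=1}^{2k}\ord_Zs_{i,c}\le\ord_Z(s\wedge s_i)+2k\,\mu_i(Z).
\]
Since $s\wedge s_i$ is a nonzero section of $\det E\boxtimes\Oscr(2n-2)$, we have $\zeta(s\wedge s_i)=e$. Multiplying by $\zeta(Z)$ and summing over $Z$ and $i$, we obtain
\begin{equation}\label{eq:pencils}
	2k\,\zeta(s)+\sum_{i,c}\zeta(s_{i,c})\le ke+2k\sum_Z\zeta(Z)\sum_{i=1}^k\mu_i(Z).
\end{equation}
The claim thus follows from the inequality
\begin{equation}\label{eq:forest}
	\sum_Z\zeta(Z)\sum_{i=1}^k\mu_i(Z)\le\sum_Z\zeta(Z)\ord_Zs=\zeta(s),
\end{equation}
which we now prove.

The curves $C\times\{\mathrm{pt}\}$ contribute nothing to \eqref{eq:forest}, since $\zeta$ vanishes on them. Nor do the curves $\{x\}\times\CP^1$, since $s$ does not vanish identically on any of them. So we may sum over the set $\Zscr$ of irreducible curves that project onto both factors of $Y$.

The group $F$ acts freely on $\Zscr$. Indeed, suppose that $\gamma Z=Z$, and let $N$ be the degree of the projection $Z\to C$. Then $\gamma$ permutes each fibre of this projection, so $\gamma^{N!}$ fixes $Z$ pointwise. As $Z$ projects onto $\CP^1$, we get $\gamma^{N!}=1$, and hence $\gamma=1$.

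Consequently, if $\Omega\subset\Zscr$ is an orbit, then the graph with vertex set $\Omega$ and edges $\{Z,\gamma_iZ\}$, for $Z\in\Omega$ and $1\le i\le k$, is the Cayley graph of $F$, which is a tree. (Here we use that $F$ is free.) For each integer $h\ge1$, the finite set $\{Z\in\Omega:\ord_Zs\ge h\}$ spans a forest. Comparing the numbers of its edges and its vertices gives
\[
	\#\{(Z,i):Z\in\Omega,\ \mu_i(Z)\ge h\}\le\#\{Z\in\Omega:\ord_Zs\ge h\}.
\]
Summing over $h$, we find that $\sum_{Z\in\Omega}\sum_i\mu_i(Z)\le\sum_{Z\in\Omega}\ord_Zs$. Since $\zeta$ is constant and nonnegative on each orbit, \eqref{eq:forest} follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:special}]
By \eqref{eq:B}, \eqref{eq:restriction}, and the two claims,
\[
	\sum_{j=1}^qB_j\cdot C\ge(m-n+1)\sum_{i,c}\big(e-\zeta(s_{i,c})\big)\ge(m-n+1)(2k^2-k)\,e=q\tau_0\,e.
\]
Thus $D_{\tau_0}\cdot C\ge0$. This applies to the normalisation of every irreducible curve in $X_{\bH^0}$.
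\end{proof}

This completes the proof of Theorem \ref{th:technical}.

\section{Proofs}
\label{sec:proofs}

\noindent
We first treat complete surfaces of bounded curvature. Theorem \ref{th:estimate} then follows by rescaling, and it allows us to remove the assumption on the curvature.

\begin{proposition}\label{pr:bounded}
Let $r\ge2$ be an integer and $\theta=1-1/r$. Let $\bH\in\Ascr_q$ be in general position, and suppose that $D_\tau$ is ample on $X_\bH$ for a rational number $\tau$ with
\begin{equation}\label{eq:numerical}
	\frac{n-1}q\le1-\tau<\frac\theta3 .
\end{equation}
Let $u:M\to\R^n$ be a complete nonflat conformal minimal immersion of bounded curvature, such that no $H_j$ contains the image of $\Gscr(u)$. Let $\Sigma\subset M$ be the set of points at which $\Gscr(u)$ meets some $H_j$ with multiplicity less than $r$. Then $\Sigma$ is not empty, and if $\Sigma$ is finite, then $u$ has finite total curvature.
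\end{proposition}

\begin{proof}
Assume that $\Sigma$ is finite, possibly empty, and rescale $u$ so that $-1\le K\le0$. Let $\lambda_j$ be a linear form that defines $H_j$.

\smallskip
\noindent{\em Step 1: a subharmonic function.} In a local coordinate $z$, let
\[
	f=2\,\partial u/\partial z,\qquad w=f\wedge f',\qquad y_j=\lambda_j(f)f'-\lambda_j(f')f.
\]
Since $u$ is nonflat, $w\not\equiv0$. Since $f\wedge y_j=\lambda_j(f)w$, also $y_j\not\equiv0$. The vector $y_j$ is the contraction of $w$ with $\lambda_j$; it lies in the span of $f$ and $f'$ and is annihilated by $\lambda_j$. A change of coordinate multiplies $f$ by a nonvanishing function $\beta$, and multiplies $w$ and $y_j$ by $\beta^3$. Hence $([w],[y_1],\ldots,[y_q])$ extends across the zeros of $w$ and the $y_j$ to a holomorphic map $\Psi:M\to X_\bH$.

Choose $N\ge1$ such that $ND_\tau$ is a line bundle generated on $X_\bH$ by finitely many sections $\sigma_i$. Give it the Hermitian metric induced by the Fubini--Study metrics on $A$ and the $B_j$. The function $\varphi=\frac1{2N}\log\sum\|\sigma_i\|^2$ is continuous, and so bounded, on $X_\bH$. If $\tilde w$ and $\tilde y_j$ are local holomorphic lifts without zeros of the components of $\Psi$, then
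\begin{equation}\label{eq:psh}
	\varphi\circ\Psi+\frac1q\sum_{j=1}^q\log|\tilde y_j|-\tau\log|\tilde w|=\frac1{2N}\log\sum_i|g_i|^2,
\end{equation}
where the $g_i$ are the holomorphic functions that represent $\Psi^*\sigma_i$ in the frame given by these lifts. They have no common zeros, so \eqref{eq:psh} is smooth and subharmonic.

Set $\alpha=\theta-3(1-\tau)$, which is positive by \eqref{eq:numerical}, and define
\[
	v=\varphi\circ\Psi+\frac1q\sum_{j=1}^q\log\frac{|y_j|}{|\lambda_j(f)|^\theta}-\tau\log|w|+\alpha\log|f|.
\]
A change of coordinate adds $(3-\theta-3\tau+\alpha)\log|\beta|=0$, so $v$ is globally defined on $M$. It is smooth except for logarithmic singularities on a discrete set. By \eqref{eq:metric} and \eqref{eq:psh},
\begin{equation}\label{eq:laplacian}
	\Delta v\ge\alpha|K|\,dA+2\pi\sum_{p\in M}\kappa(p)\,\delta_p,
\end{equation}
where $\delta_p$ is the unit mass at $p$ and
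\[
	\kappa(p)=\frac1q\sum_{j=1}^q\big(\ord_py_j-\theta\ord_p\lambda_j(f)\big)-\tau\ord_pw.
\]
Let $p\notin\Sigma$. If $e_j=\ord_p\lambda_j(f)$ is positive, then $e_j\ge r$, so $\ord_py_j\ge e_j-1\ge\theta e_j$. By general position, there are at most $n-1$ such indices $j$. For the others we use $\ord_py_j\ge\ord_pw$. By \eqref{eq:numerical}, we conclude that
\begin{equation}\label{eq:kappa}
	\kappa(p)\ge\Big(1-\frac{n-1}q-\tau\Big)\ord_pw\ge0\quad\text{for all }p\in M\setminus\Sigma.
\end{equation}

\smallskip
\noindent{\em Step 2: $v$ is bounded above outside the compact set $L_0=\{\dist(\cdot,\Sigma)\le1\}$.} Here $L_0$ is empty if $\Sigma$ is. By continuity, it is enough to bound $v(p)$ at the points $p\notin L_0$ where $w$ and all the $\lambda_j(f)$ are nonzero. The constants $c_1,c_2,\ldots>0$ below do not depend on $p$.

In the universal covering of $M$, let $\varrho$ be the distance from a point over $p$. Since the metric is complete and $K\le0$, the ball $\{\varrho<1\}$ is a relatively compact disc. We use as a coordinate a conformal map $z$ of this ball onto the unit disc that takes the centre to $0$. As $K\ge-1$, the Laplacian comparison theorem shows that $\log\tanh(\varrho/2)$ is superharmonic off the centre. The function
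\[
	\log\frac{\tanh(\varrho/2)}{\tanh(1/2)}-\log|z|
\]
is therefore superharmonic on the punctured ball. It is bounded near the centre and tends to $0$ at the boundary, so it is nonnegative. Letting $z\to0$, we get $|f(0)|\ge c_1$. On the other hand, $u$ is harmonic and $|u-u(p)|<1$ on the ball, so $|f|+|f'|\le c_2$ for $|z|\le1/2$. In particular, $|w(0)|\le c_2^2$.

For a suitable $c_3$, the function $g=\lambda_j(f)/c_3$ satisfies $|g|<1$ on $\{|z|<1/2\}$, and its zeros there have multiplicity at least $r$. The pseudometric
\[
	\frac{|g'|\,|dz|}{r\,|g|^\theta\,(1-|g|^{2/r})}
\]
is continuous. Where it is positive, it is locally the pullback of the Poincar\'e metric by a holomorphic branch of $g^{1/r}$. By the Ahlfors--Schwarz lemma \cite{Ahlfors}, it is dominated by the Poincar\'e metric of $\{|z|<1/2\}$, so $|g'(0)|\le2r|g(0)|^\theta$. Together with $|g(0)|\le|g(0)|^\theta$, this gives
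\begin{equation}\label{eq:near}
	|y_j|\le c_4|\lambda_j(f)|^\theta\quad\text{at $z=0$, for all }j.
\end{equation}
Since the hyperplanes are in general position and $|f(0)|\ge c_1$, we can find $q-n+1$ indices $j$ with $|\lambda_j(f(0))|\ge c_5$. For these,
\begin{equation}\label{eq:far}
	|y_j|\le c_6|w|\,|\lambda_j(f)|^\theta\quad\text{at }z=0.
\end{equation}
Using \eqref{eq:far} for these indices and \eqref{eq:near} for the remaining $n-1$, we obtain
\[
	v(p)\le c_7+\Big(1-\frac{n-1}q-\tau\Big)\log|w(0)|\le c_8,
\]
because the coefficient of the logarithm is nonnegative.

\smallskip
\noindent{\em Step 3: $M$ is parabolic.} Suppose that $M$ has a positive Green function $G$, normalised by $\Delta G(\cdot,p)=-\delta_p$. By \eqref{eq:laplacian}, \eqref{eq:kappa}, and Step 2, if $b>0$ is large, then
\[
	v_1=v-b\sum_{p\in\Sigma}G(\cdot,p)
\]
is subharmonic and bounded above on $M$, and $\Delta v_1\ge\alpha|K|\,dA$. By the Riesz decomposition theorem, the potential
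\[
	\psi=\int_MG(\cdot,p)\,|K(p)|\,dA(p)
\]
satisfies $0\le\psi\le(\sup v_1-v_1)/\alpha$. Thus $\psi$ is locally integrable and solves $\Delta\psi=-|K|\,dA$, so it is smooth. By \eqref{eq:metric}, the metric $e^{2\psi}ds^2$ is flat. It dominates $ds^2$, so it is complete, and the universal covering of $M$ is conformally $\C$. The lift of $\psi$ to $\C$ is a nonnegative superharmonic function, hence constant. This gives $K\equiv0$, a contradiction.

\smallskip
\noindent{\em Step 4: conclusion.} If $\Sigma$ were empty, then $v$ would be subharmonic and bounded above on the parabolic surface $M$. It would then be constant, and \eqref{eq:laplacian} would give $K\equiv0$. So $\Sigma$ is not empty.

Take a smoothly bounded compact domain $L$ with $L_0$ in its interior, and an exhaustion of $M$ by smoothly bounded relatively compact domains $M_\nu\supset L$. We choose their boundaries to avoid the singularities of $v$. Subtracting a constant, we may assume that $v\le0$ outside $L$. Let $h_\nu$ be the harmonic function on $M_\nu\setminus L$ with boundary values $1$ on $bL$ and $0$ on $bM_\nu$. Since $M$ is parabolic, $h_\nu$ increases to $1$, and the derivatives of $h_\nu$ are uniformly bounded on $bL$. Write $\partial_{\mathbf n}$ for the outer normal derivative of $M_\nu\setminus L$. By \eqref{eq:laplacian}, \eqref{eq:kappa}, and Green's formula,
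\[
	\alpha\int_{M_\nu\setminus L}h_\nu|K|\,dA\le\int_{bL}\big(\partial_{\mathbf n}v-v\,\partial_{\mathbf n}h_\nu\big)\,ds-\int_{bM_\nu}v\,\partial_{\mathbf n}h_\nu\,ds.
\]
The integral over $bL$ is bounded independently of $\nu$. The integral over $bM_\nu$ is nonnegative, since $v\le0$ and $\partial_{\mathbf n}h_\nu\le0$ there. Letting $\nu\to\infty$, we conclude that $\int_M|K|\,dA<\infty$.
\end{proof}

We shall use Theorem \ref{th:technical} with two choices of the parameters, writing $q_0=2k^2m$.

\begin{itemize}
\item[(I)] $k=2$ and $m=9n-8$, so $q_0=72n-64$ and $\tau_0>\frac34\cdot\frac89=\frac23$. We fix a rational $\tau\in(\frac23,\tau_0)$ and then an integer $r\ge2$ with $3(1-\tau)<1-1/r$.
\smallskip
\item[(II)] $k=4$ and $m=21n-20$, so $q_0=672n-640$ and $\tau_0>\frac78\cdot\frac{20}{21}=\frac56$. We fix a rational $\tau\in(\frac56,\tau_0)$ and take $r=2$.
\end{itemize}
In both cases $1-\tau>1/8>(n-1)/q_0$, so \eqref{eq:numerical} holds with $q_0$ in place of $q$. Also, $q_0+n-2$ is less than $73n$ in case (I) and less than $673n$ in case (II).

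Call $\bH\in\Ascr_q$ {\em admissible} if it is in general position and if, in both cases, $D_\tau$ is ample on $X_{\bH'}$ for every subfamily $\bH'$ of $\bH$ with $q_0$ members. By Theorem \ref{th:technical}, each of these finitely many conditions holds on a nonempty Zariski open subset of $\Ascr_q$. So a generic $\bH$ is admissible, and it suffices to prove the two main theorems for admissible $\bH$. Note that the image of a nonconstant map lies in at most $n-2$ hyperplanes in general position, since any $n-1$ of them meet in a single point.

\begin{proof}[Proof of Theorem \ref{th:estimate}]
We use case (I) for omitted hyperplanes and case (II) for hyperplanes that are nowhere met transversely. In either case, there is a set $J$ of at least $q_0+n-2$ indices such that
\begin{equation}\label{eq:ramified}
	\text{$\lambda_j(f)$ has no zero of multiplicity less than $r$, for all $j\in J$.}
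\end{equation}
This allows $\lambda_j(f)$ to vanish identically.

Suppose that the estimate fails. Then there are immersions $u_\nu:M_\nu\to\R^n$ satisfying \eqref{eq:ramified} with the same set $J$, points $p_\nu\in M_\nu$, and radii $R_\nu<d(p_\nu)$ such that $R_\nu|K(p_\nu)|^{1/2}\to\infty$. The closed intrinsic ball of radius $R_\nu$ about $p_\nu$ is compact. Let $x_\nu$ be a point of this ball at which
\[
	|K|^{1/2}\big(R_\nu-\dist(p_\nu,\cdot)\big)
\]
attains its maximum, and call the maximum $2\rho_\nu$. Then $\rho_\nu\to\infty$. Translate and rescale $u_\nu$ so that $u_\nu(x_\nu)=0$ and $K(x_\nu)=-1$; this does not change the Gauss map. The closed ball of radius $\rho_\nu$ about $x_\nu$ is now compact, and $|K|\le4$ on it by the choice of $x_\nu$.

Since $K\le0$, the exponential map at $x_\nu$ is an immersion of the disc of radius $\rho_\nu$ in $\R^2$, which we take to preserve the orientation, and the pulled back metric dominates the Euclidean one. The squared norm of the second fundamental form of a minimal surface is $2|K|$. Hence our surfaces are locally graphs of uniform size and bounded slope, and elliptic estimates bound all the derivatives of $u_\nu\circ\exp_{x_\nu}$ on compact sets. A subsequence converges smoothly on compact sets to a minimal immersion $u:\R^2\to\R^n$. Its metric dominates the Euclidean metric, so it is complete, and it satisfies $|K|\le4$ and $K(0)=-1$.

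Give $\R^2$ the conformal structure induced by $u$. As the metrics converge smoothly, near each point we can choose isothermal coordinates for them that converge as well. In these coordinates, the holomorphic maps $f_\nu$ converge locally uniformly to $f$. By Hurwitz's theorem, $u$ satisfies \eqref{eq:ramified}. Since $u$ is nonflat, there are $q_0$ indices $j\in J$ with $\lambda_j(f)\not\equiv0$. For the corresponding hyperplanes, the set $\Sigma$ in Proposition \ref{pr:bounded} is empty, which contradicts that proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:picard}]
On a complete surface, $d\equiv\infty$. So (a) and (b) follow from Theorem \ref{th:estimate}.

(c) Suppose that $73n$ of the hyperplanes are met at only finitely many points, or that $673n$ of them are met transversely at only finitely many points. Let $\Sigma_0\subset M$ be the finite set of these points. Theorem \ref{th:estimate} applies to the restriction of $u$ to $M\setminus\Sigma_0$. Since $u$ is complete, it gives $|K|\le c\,\dist(\cdot,\Sigma_0)^{-2}$, and so $K$ is bounded on $M$. Among the hyperplanes in question, choose $q_0$ that do not contain the image of $\Gscr(u)$, with $q_0$ as in case (I) or (II), respectively. For these, the set $\Sigma$ in Proposition \ref{pr:bounded} is contained in $\Sigma_0$. Hence $u$ has finite total curvature.
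\end{proof}

\section{The lower bound}
\label{sec:lower}

\noindent
We combine Voss's construction of complete minimal surfaces (see \cite[Chapter 8]{Osserman}) with a version for the quadric of Snurnitsyn's construction of a line that meets an arrangement in few points \cite{Snurnitsyn}.

\begin{lemma}\label{lem:line}
Let $n\ge4$. For generic $\bH\in\Ascr_{2n-4}$, there is a line in $\bQ^{n-2}$ that meets $H_1\cup\cdots\cup H_{2n-4}$ in at most three points.
\end{lemma}

\begin{proof}
The set of such $\bH$ is constructible, so it is enough to show that it is dense. Let $H_1,\ldots,H_{n-2}$ be any hyperplanes that are not tangent to $\bQ^{n-2}$, and let $p_1$ be a point of $\bQ^{n-2}$ that lies in all of them. Let $T$ be the tangent hyperplane to the quadric at $p_1$. The cone $W=T\cap\bQ^{n-2}$ has pure dimension $n-3$, and it is the union of the lines in the quadric through $p_1$.

No component of $W$ lies in any of $H_1,\ldots,H_{n-2}$. For $n\ge5$, this is because $W$ is irreducible and spans $T$. For $n=4$, it is because a plane that contains a line of $\bQ^2$ is tangent to $\bQ^2$. Hence $W'=W\cap(H_1\cup\cdots\cup H_{n-2})$ has dimension at most $n-4$.

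For generic $H_{n-1},\ldots,H_{2n-4}$, none of these hyperplanes contains $p_1$, and the first $n-3$ of them have a common point $p_2\in W\setminus W'$. The line through $p_1$ and $p_2$ lies in $\bQ^{n-2}$ and in none of the $H_j$. It meets $H_1,\ldots,H_{n-2}$ at $p_1$, it meets $H_{n-1},\ldots,H_{2n-5}$ at $p_2$, and it meets $H_{2n-4}$ in one point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lower}]
If $n\ge4$, let $R$ be the line given by Lemma \ref{lem:line} and set $b=1$. If $n=3$, let $R$ be the conic $\bQ^1$ and set $b=2$. In both cases, $R\subset\bQ^{n-2}$ is a smooth rational curve of degree $b$ that meets the union of the hyperplanes in at most $b+2$ points. Parametrise $R$ by a polynomial map $P:\C\to\C^n\setminus\{0\}$ of degree $b$ so that these points correspond to a subset of $\{z_1,\ldots,z_{b+1},\infty\}$, where $z_1,\ldots,z_{b+1}\in\C$ are distinct. The $\C^n$-valued form
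\[
	\Phi=\frac{P(z)\,dz}{(z-z_1)\cdots(z-z_{b+1})}
\]
satisfies $\sum\Phi_i^2=0$, has no zeros, and has simple poles at $z_1,\ldots,z_{b+1},\infty$. So $|\Phi|^2$ is a complete metric on $\C\setminus\{z_1,\ldots,z_{b+1}\}$. The universal covering of this domain is the disc, and on it $u=\Re\int\Phi$ is a complete conformal minimal immersion. Its Gauss map is the lift of $[P]$, which is nonconstant and omits $H_1,\ldots,H_{2n-4}$.
\end{proof}

\end{document}
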